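\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{pbm}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pk}{\mathfrak{a}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\srw}{{\sc srw}}
\newcommand{\orrw}{{\sc orrw}}

\begin{document}
\title[Weakly self-interacting planar walks]{Weakly self-interacting planar walks\\ via the influence of a single vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple a walk on $\Z^2$ having any local, reflection symmetric self-interaction of strength $\delta$ to simple random walk, up to time $\exp(\delta^{-1/100})$. This covers the once-reinforced walk and the true self-avoiding walk with bond repulsion. We also prove that the once-reinforced walk on $\Z^2$ is recurrent when the reinforcement of the edge $e$ decays like $(\log|e|)^{-60}$. Both results follow from a bound of order $r^{-2}$, up to logarithms, on the influence of one vertex on all that can be observed at distance $r$ from it.
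\end{abstract}
\maketitle

\section{Introduction}

Does a random walk keep its type when the conductances increase in time? If they do so independently of the walk, a positive answer was conjectured in \cite{ABGK,DHS}. Its transient half was proved in \cite{DHMP} under an isoperimetric assumption, by means of evolving sets, and both halves are now known in general \cite{LP,Mo}. No such principle holds once the walk itself drives the change. By \cite[Theorem 6.1]{ABGK}, conductances on $\Z^2$ that increase adaptively within $[1,2]$ can make the walk transient.

The basic adaptive example is the once-reinforced random walk (\orrw) of \cite{Da}, in which the conductance of an edge is multiplied by $1+\delta$ at its first crossing. It is understood on trees \cite{CKS}, on the ladder \cite{Se}, and on cylinders for large $\delta$ \cite{KSS}. For small $\delta$ it is transient and diffusive on $\Z^d$, by \cite{EK} for $d\ge6$ and by \cite{CT2} for $d\ge4$. These proofs exploit how seldom the walk meets its distant past, whereas a planar walk meets its past all the time.

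Sidoravicius conjectured that \orrw\ on $\Z^2$ is recurrent (see \cite{KSS}), but little has been proved there. The range after $n$ steps is at least of order $n^{2/3}$ \cite{BP}, the order predicted for a collapsed walk. Simulations disagree on whether weak reinforcement eventually produces such a collapse \cite{FGP,OTBHB}. The change of measure of \cite{CT1} makes \orrw\ close in total variation to simple random walk (\srw) only while its range is small compared with $\delta^{-2}$.

Here we show that a planar walk does not feel a weak symmetric self-interaction before a stretched exponential time, and that \orrw\ on $\Z^2$ is recurrent when its reinforcement decays like a power of the logarithm. Recurrence for a constant $\delta>0$ remains open. We use neither monotonicity nor an invariant measure, so we start with a general class of interactions. Throughout, $|z|$ is the supremum norm, $B(y,r)=\{z\in\Z^2:|z-y|\le r\}$ and $B_r=B(0,r)$.

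\begin{defn}\label{def-rule}
A \emph{word} $w$ is a finite sequence of letters $(a,b)$, where $b$ is a unit vector of $\Z^2$ and $a$ is a unit vector or zero. Its length is $|w|$, and $-w$ is obtained by negating all entries. A \emph{rule} is a family of probability measures $q(\cdot\,|\,w,a)$ on the unit vectors.

The corresponding walk starts at $X_0=0$. Each vertex keeps the word of the steps by which the walk arrived and left on its earlier visits there, with $a=0$ at time zero. Upon arriving by the step $a$ at a vertex whose word is $w$, the walk leaves by the step $b$ with probability $q(b\,|\,w,a)$. The rule is \emph{symmetric} if $q(-b\,|-w,-a)=q(b\,|\,w,a)$, and \emph{$\delta$-weak} if
\[
|4q(b\,|\,w,a)-1|\le\delta\,(|w|+1)\qquad\text{for all } w,a,b.
\]
\end{defn}

\begin{thm}\label{thm-couple}
There is $\delta_0>0$ such that the following holds for all $\delta\in(0,\delta_0]$ and
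\[
2\le n\le\exp(\delta^{-1/100}).
\]
The walk $X$ of any symmetric $\delta$-weak rule can be coupled with a \srw\ $S$ so that, with probability at least $1-\delta^{1/100}$,
\[
\max_{k\le n}|X_k-S_k|\le\delta^{1/100}\sqrt n,\qquad
\big|\,\#X[0,n]-\#S[0,n]\,\big|\le\delta^{1/100}\frac{n}{\log n},
\]
and the two walks visit the origin equally often by time $n$.
\end{thm}

\begin{remark}\label{rmk-ex}
Suppose that an edge crossed $j$ times has conductance $f(j)$. The word at a vertex and the arrival step determine the crossing numbers of its four edges, which at the $k$-th visit are at most $2k$. We therefore get symmetric $C\delta$-weak rules from \orrw, where $f(j)=1+\delta\mathbf 1_{j\ge1}$, from linear reinforcement, where $f(j)=1+\delta j$, and from the true self-avoiding walk with bond repulsion \cite{APP,To}, where $f(j)=e^{-\delta j}$. Another example is the annealed walk in a weak i.i.d.\ random environment, or cookie environment, whose law is invariant under $z\mapsto-z$.

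The closest planar result we know of is the weak coupling invariance principle of \cite{CG} for the self-repelling Brownian polymer. It reaches the critical scale for that model, using its explicit Gaussian stationary measure.
\end{remark}

\begin{remark}
Symmetry is needed, since a constant drift $\delta$ is visible at time $\delta^{-2}$. Further, the time horizon cannot exceed $\exp(C/\delta)$. Indeed, consider the rule that is uniform during the first $\lceil3/\delta\rceil$ visits to a vertex and afterwards reverses the last step. It is symmetric and $\delta$-weak. Given any past, with probability at least $e^{-C/\delta}$ the walk retraces its last edge until both endpoints have used up their uniform visits, and then it stays on that edge forever. We have not tried to optimize the exponent $1/100$.
\end{remark}

Combining Theorem \ref{thm-couple} with Donsker's theorem and \cite{DE,ET} gives the following.

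\begin{cor}
Let $\delta\to0$ and $n\to\infty$ with $\log n\le\delta^{-1/100}$. Uniformly over symmetric $\delta$-weak rules, $(\sqrt{2/n}\,X_{\lfloor nt\rfloor})_{t\le1}$ converges in law to planar Brownian motion, $\#X[0,n]\,(\log n)/n\to\pi$ in probability, and $\pi/\log n$ times the number of visits to the origin by time $n$ converges to the standard exponential law. For small fixed $\delta$, the walk returns to the origin with probability at least $1-C\delta^{1/100}$.
\end{cor}

In particular, weakly reinforced \orrw\ cannot collapse before a stretched exponential time. When the reinforcement decays slowly, our errors are summable over all scales, and we obtain recurrence. Write $|e|$ for the distance of the edge $e$ from the origin.

\begin{thm}\label{thm-rec}
Let each edge $e$ of $\Z^2$ have conductance $1/(1+\delta_e)$ until its first crossing and conductance $1$ afterwards, where $\delta_e>-1$. Suppose that for some finite $C_0$, all $|e|\ge2$ and all $e'$ sharing an endpoint with $e$,
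\begin{equation}\label{eq-decay}
|\delta_e|\le\frac{C_0}{(\log|e|)^{60}},\qquad
|\delta_e-\delta_{e'}|\le\frac{C_0}{|e|\,(\log|e|)^{60}}.
\end{equation}
Then almost surely the walk visits every vertex infinitely often.
\end{thm}

\noindent
For example, one may take $\delta_e=b\,(\log(2+|e|))^{-60}$ with any $b>0$. A constant $\delta_e$ would give the usual \orrw.

\smallskip
To prove these theorems we switch the interaction on gradually and add up the effects of the individual vertices. The next two definitions say how such an effect is measured. They depend on a large integer $L$, which bounds the logarithm of the scales considered, through
\[
N:=L^5,\qquad \ep:=L^{-50}.
\]

\begin{defn}\label{def-field}
A \emph{perturbation} is a real function $\psi$ of words that depends only on the first $N$ letters, vanishes on the empty word, and satisfies $\frac14\sum_b\psi(w(a,b))=\psi(w)$ for all $w,a$. We set $\|\psi\|=\max|\psi|$ and $\bar\psi(w)=\psi(-w)$.

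A \emph{field} on $D\subset\Z^2$ is a family $\phi=(\phi_z)_{z\in D}$ of perturbations with $\|\phi_z\|\le\ep$. It prescribes at $z$ the rule
\[
q_z(b\,|\,w,a)=\frac{1+\phi_z(w(a,b))}{4(1+\phi_z(w))},
\]
which is uniform after $N$ visits. The field is \emph{$r$-regular} on $D$ if, for all $z\in D$ and all its neighbors $z'\in D$,
\begin{equation}\label{eq-reg}
\|\phi_z-\bar\phi_z\|\le\ep/r,\qquad\|\phi_z-\phi_{z'}\|\le\ep/r .
\end{equation}
\end{defn}

\begin{defn}\label{def-channel}
A \emph{history} of a box $D$ is a finite sequence $h=(u_1,u_1',\dots,u_k,u_k')$ of oriented edges, with $u_j$ entering $D$ and $u_j'$ leaving it. A \emph{filling} $\gamma$ of $h$ is a sequence of $k$ paths, called \emph{passages}, of which the $j$-th starts with $u_j$, ends with $u_j'$ and otherwise stays in $D$. It leaves a word $w_z$ at each $z\in D$. The \emph{response} of $D$ under the field $\phi$ is
\[
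K^\phi_D(h):=\sum_{\gamma\text{ fills }h}W_\phi(\gamma),\qquad
W_\phi(\gamma):=\prod_{z\in D}4^{-|w_z|}\big(1+\phi_z(w_z)\big).
\]
A \emph{channel} is a function $K\ge0$ of histories with $K(\varnothing)=1$ and $\sum_{u'}K(h,u,u')=K(h)$ for all $h,u$. For a real function $\Delta$ of histories, $\|\Delta\|$ is the least $M$ such that $|\Delta|\le MK$ for some channel $K$.
\end{defn}

A channel is a device with memory that answers each entrance by a random exit, and $K^\phi_D$ is one. The norm of the difference of two channels measures how well an outside observer can tell them apart, when he may send the walk in as often as he likes, at places chosen in view of the earlier exits. The response is affine in each $\phi_y$, and we write $\partial_{y,\psi}$ for its derivative in $\phi_y$ in the direction $\psi$. Here is our main estimate.

\begin{thm}\label{thm-infl}
There is $L_0$ such that the following holds for $L\ge L_0$ and $0<r\le e^L$. If $\phi$ is $r$-regular on $D=B(y,r)$, then for every perturbation $\psi$,
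\begin{equation}\label{eq-infl}
\big\|\partial_{y,\psi}K^\phi_D\big\|\le L^{17}\Big(\frac{\|\psi\|}{r^2}+\frac{\|\psi-\bar\psi\|}{r}\Big).
\end{equation}
\end{thm}

\begin{remark}
The exponent $2$ is exactly what is needed in the plane, as $\sum_{0<|y|\le r}|y|^{-2}\asymp\log r$. It also allows an induction on $r$. By the estimate at smaller scales, the interaction may be removed from an annulus around $y$ at a small \emph{relative} cost. An annulus free of interaction then damps the first angular mode by the ratio of its radii and the higher modes by at least its square, and symmetry removes the first mode.
\end{remark}

\begin{remark}
Several ingredients are borrowed. The norm of Definition \ref{def-channel} is, up to a factor $2$, the distinguishing advantage of random systems in cryptography, and parts (a) and (b) of Lemma \ref{lem-norm} are versions of results of \cite{MPR,LM}. Our interpolation is of Russo and Lindeberg type. Estimates that are uniform over the way a walk re-enters a box appear in \cite{EK}, and the decoupling of excursions across an annulus is familiar from \cite{DPRZ}. The use of symmetry within an induction on scales goes back to work on random environments in $d\ge3$ \cite{BK,BZ}.
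\end{remark}

The following questions are left open.

\begin{pbm}
Is \orrw\ on $\Z^2$ recurrent and diffusive for small constant $\delta$? Our bound on the total influence of a dyadic annulus grows with the scale, and it cannot be summed for constant $\delta$.
\end{pbm}

\begin{pbm}
(a). Find the best exponent in place of $1/100$ in the time horizon of Theorem \ref{thm-couple}.
\newline
(b). Extend that theorem to rules that also read the words at neighboring vertices, as in site reinforcement.
\end{pbm}

We prove Theorem \ref{thm-infl} in Section \ref{sec-infl} and deduce Theorems \ref{thm-couple} and \ref{thm-rec} from it in Section \ref{sec-appl}.

\section{Proof of Theorem \ref{thm-infl}}\label{sec-infl}

The letters $c,C$ denote positive absolute constants, and $L$ is large compared with all of them. We use two facts about \srw\ (see \cite[Sections 4.4 and 6.3]{LL}). First, the potential kernel $\pk\ge0$ is harmonic off the origin, vanishes at the origin, equals $1$ at its neighbors, and satisfies $\pk(z)=\frac2\pi\log\|z\|_2+\text{const}+O(|z|^{-2})$. Second, if $f\ge0$ is harmonic on $B_r$, then on $B_{r/4}$ its first and second differences are $O(f(0)/r)$ and $O(f(0)/r^2)$.

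Given a field $\phi$, set
\[
g_{y,\psi}:=\frac{\psi(w_y)}{1+\phi_y(w_y)},\qquad\text{so that}\qquad|g_{y,\psi}|\le2\|\psi\| .
\]
An \emph{insertion} in $D$ is a linear combination $g$ of non-empty products of such factors, each product being over distinct vertices of $D$. Every factor is a martingale for the walk that changes only at steps from its own vertex. Hence $g$ is a bounded martingale starting from $0$. Inside an expectation, $g$ stands for its final value. Let
\[
\Delta_D[\phi,g](h):=\sum_{\gamma\text{ fills }h}W_\phi(\gamma)g(\gamma),
\]
and abbreviate $\Delta_{B_r}$ to $\Delta_r$. Then $\partial_{y,\psi}K_D^\phi=\Delta_D[\phi,g_{y,\psi}]$ and $\|\Delta_D[\phi,g]\|\le\|g\|_\infty$.

Suppose that $\phi^t=(1-t)\phi^0+t\phi^1$, where $\phi^0$ and $\phi^1$ differ at finitely many vertices, none of which is used by $g$. Write $g_y$ for $g_{y,\phi^1_y-\phi^0_y}$ in the field $\phi^t$. The product rule gives
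\begin{align}
\Delta_D[\phi^1,g]-\Delta_D[\phi^0,g]&=\int_0^1\sum_{y\in D}\Delta_D[\phi^t,g\,g_y]\,dt,\label{eq-russo1}\\
\P^1(E)-\P^0(E)&=\int_0^1\sum_y\E^t[g_y;E]\,dt.\label{eq-russo2}
\end{align}
The second formula holds for any event $E$, whatever fixed mechanism moves the walk at the other vertices.

Consider a walk that is never started inside the box $D$. Its \emph{trace} is obtained by deleting all steps between two vertices of $D$. For all walks below, the moves from vertices outside $D$ depend on the past only through the trace. So we may let any channel \emph{operate} $D$, that is, choose the exits from it. An event is \emph{$D$-blind} if it is a union of cylinder sets of the trace.

\begin{lem}\label{lem-norm}
(a). A \emph{tester} is a strategy that, given the history so far, either stops or picks the next entering edge, and that stops after a bounded number of passages. Then $\|\Delta\|$ is the supremum over testers of $\sum_h|\Delta(h)|$, summed over the histories at which the tester stops.
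\newline
(b). If $g_1,g_2$ are insertions in disjoint boxes $D_1,D_2\subset D$, then
\[
\|\Delta_D[\phi,g_1]\|\le\|\Delta_{D_1}[\phi,g_1]\|,\qquad
\|\Delta_D[\phi,g_1g_2]\|\le\|\Delta_{D_1}[\phi,g_1]\|\,\|\Delta_{D_2}[\phi,g_2]\|.
\]
(c). For any insertion $g$ in $D$ there is a channel such that the law $\P'$ of the walk with $D$ operated by this channel satisfies
\[
|\E[g;E]|\le\|\Delta_D[\phi,g]\|\;\P'(E)\qquad\text{for all $D$-blind events }E.
\]
\end{lem}

\begin{proof}
If $M\ge0$ and $\sum_{u'}M(h,u,u')\le M(h)$ for all $h,u$, then assigning the missing mass to an arbitrary exit shows that $\|M\|\le M(\varnothing)$.

(a). A channel has total mass one under each tester, so the supremum is at most $\|\Delta\|$. Conversely, let $M_0=|\Delta|$ and
\[
M_{k+1}(h)=\max\Big\{|\Delta(h)|,\ \max_u\sum_{u'}M_k(h,u,u')\Big\}.
\]
Then $M_k(\varnothing)$ is the best sum for testers that use at most $k$ passages. Apply the preceding observation to the increasing limit $M\ge|\Delta|$ of $M_k$.

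(b). Fix the steps of a filling other than those within $D_1$ or within $D_2$. They determine histories $h_1,h_2$ of these boxes, and summing over the remaining steps produces the factors $\Delta_{D_i}[\phi,g_i](h_i)$. Bound each factor by its norm times a channel. Apart from the two norms, what is left is the probability of the given exits from $D$ when these channels operate $D_1$ and $D_2$. This has norm at most one by the observation above. The case of one box is the same.

(c). Write $E$ as a disjoint union of cylinders of the trace, and stop the martingale $g$ at the end of each. On a cylinder that induces the history $h$, summing over fillings gives the factor $\Delta_D[\phi,g](h)$, which we bound by its norm times a channel.
\end{proof}

The interaction will be switched off with the following cutoffs. For a finite set $Z\ni0$, a \emph{$Z$-profile} is a function $\chi:\Z^2\to[0,1]$ such that
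\[
|\chi(z)-\chi(z')|\le\frac{4}{1+\dist(z,Z)}\qquad\text{for all neighbors }z,z'.
\]
This class grows with $Z$. It is closed under minima, maxima, convex combinations and $\chi\mapsto1-\chi$. With $\eta(t):=\min\{1,(2-t)_+\}$, it contains $\eta(|\cdot-v|/t)$ for all $v\in Z$ and $t\ge1$. A field is \emph{tame} on $B_r$ if \eqref{eq-reg} holds there with $10\ep/(1+|z|)$ in place of $\ep/r$. Fields, profiles and insertions are called \emph{even} if they are invariant under $z\mapsto-z$. For a field this means that $\phi_{-z}=\bar\phi_z$.

The bound \eqref{eq-infl} is trivial for $r\le4$. For the rest of this section we fix $R\in(4,e^L]$ and \emph{assume that Theorem \ref{thm-infl} holds for all $r\le R/2$}. It suffices to deduce it for $r=R$, with a lower bound on $L$ that does not depend on $R$.

We shall mostly use this hypothesis as follows. Let $\phi$ be tame on $B_r\ni y$, let $\chi$ be a $Z$-profile, and let $0<\rho\le\min\{\dist(y,Z)/20,R/2\}$. Suppose that $B(y,\rho)\subset B_r$, or that $\chi$ vanishes off $B_r$. On $B(y,\rho)$, the two differences in \eqref{eq-reg} for the field $\chi\phi$ are at most $14\ep/(19\rho)$. So this field is $\rho$-regular there, and
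\begin{equation}\label{eq-one}
\big\|\partial_{y,\theta\phi_y}K^{\chi\phi}_{B(y,\rho)}\big\|\le2L^{17}\ep\rho^{-2}\qquad\text{for }|\theta|\le1.
\end{equation}

Although the observer may use any number of passages, a box stops reacting once all its vertices have been visited $N$ times. The next two lemmas show that this happens soon. They also give the upper bound on local times needed in Section \ref{sec-appl}. Fix a large absolute constant $H$ and set
\[
m:=L^7,\qquad\Lambda:=L^{12},\qquad J:=2L^3.
\]
Let $1\le s\le R$ and $x\in B_s$. A \emph{round} is a walk started in $B_{3s}$ and run until it leaves $B_{Hs}$. We treat two experiments together, each with its own event $F_x$.
\begin{itemize}
\item[(E1)] We run $m$ successive rounds, without erasing the words in between. Each starts at a point of $B_{3s}\setminus B_{2s}$, chosen by a fixed, possibly randomized, function of the earlier starting and ending points. The event $F_x$ is that all $m$ rounds end and $x$ is visited fewer than $N$ times.
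\item[(E2)] We run one round from the origin. The event $F_x$ is that $x$ is visited more than $N$ times.
\end{itemize}
For a list $y_1,\dots,y_j\in B_s$ with $j\le J$, let
\[
Z_i:=\{0,x,y_1,\dots,y_i\},\qquad\rho_i:=\dist(y_i,Z_{i-1})/\Lambda,\qquad Q_i:=B(y_i,\rho_i).
\]
The list is \emph{admissible} if all $\rho_i\ge1$ and $|y_i-y_k|>2\rho_k$ whenever $k<i$. The boxes $Q_i$ are then disjoint.

\begin{lem}\label{lem-wild}
Given an admissible list, let arbitrary channels operate the boxes $Q_i$. Suppose that the walk makes arbitrary nearest neighbor steps in the rest of $\bigcup_iB(y_i,4\rho_i)$, and \srw\ steps everywhere else. Then $\P(F_x)\le e^{-cL^4}$ in both experiments.
\end{lem}

\begin{proof}
Let $d_i=|y_i-x|$ and $\lambda_i=(\rho_i/d_i)^{1/2}\le\Lambda^{-1/2}$. The functions
\[
\pk_i(z):=\max\big\{\pk(z-y_i),\tfrac2\pi\log\rho_i\big\}=\tfrac2\pi\log(|z-y_i|\vee\rho_i)+O(1)
\]
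are subharmonic, with first differences $O(1/(1+|z-y_i|))$. Set
\[
V:=\sum_i\lambda_i\pk_i,\qquad f_\pm:=V\pm\pk(\cdot-x).
\]
Both $f_\pm$ are subharmonic off $x$, and $0\le V\le CJ\Lambda^{-1/2}L\le\frac12$ on $B_{2Hs}$. We claim that
\begin{equation}\label{eq-well}
f_\pm(z')\ge f_\pm(z)\qquad\text{if }|z-y_i|\le4\rho_i\text{ and }H\rho_i<|z'-y_i|\le2H\rho_i.
\end{equation}
As $H$ is large, $\lambda_i\pk_i$ gains at least $\lambda_i$ from $z$ to $z'$. Since $J\Lambda^{-1/3}=2/L$, it is enough to show that every other term of $f_\pm$ oscillates on $B(y_i,2H\rho_i)$ by at most $C\Lambda^{-1/3}\lambda_i$.

The oscillation of $\pk(\cdot-x)$ is at most $C\rho_i/d_i=C\lambda_i^2$. Next let $k\ne i$ and $d=|y_i-y_k|$, so that $\rho_i\rho_k\le d^2/\Lambda$ by admissibility. If $d\ge4H\rho_i$, then $\pk_k$ oscillates by at most $C\rho_i/d$, and
\[
\frac{\lambda_k\rho_i}{\lambda_id}=\frac{(\rho_i\rho_k)^{1/2}}{d}\Big(\frac{d_i}{d_k}\Big)^{1/2}.
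\]
This is at most $2\Lambda^{-1/2}$ when $d_k\ge d_i/2$. Otherwise $d\ge d_i/2$, and it is at most $2\lambda_i\lambda_k$. If instead $d<4H\rho_i$, then $k>i$, $\rho_k\le C\rho_i/\Lambda$ and $d_k\ge d_i/2$. In that case $\lambda_k\le2\lambda_i(\rho_k/\rho_i)^{1/2}$, while $\pk_k$ oscillates by at most $C\log(\rho_i/\rho_k)$. This proves \eqref{eq-well}.

Now observe the walk along the following stopping times. If it is in some $B(y_i,4\rho_i)$, pick such an $i$ and wait until it is outside $B(y_i,H\rho_i)$. Otherwise wait for one step. The box $B(y_i,H\rho_i)$ misses $Q_k$ for $k<i$, and any later $Q_k$ that meets it has $\rho_k\le\rho_i$. Hence the waiting period ends within $B(y_i,2H\rho_i)\subset B_{2s}\setminus\{x\}$. By \eqref{eq-well}, $f_\pm$ are submartingales along these times, until the walk hits $x$ or the round ends. The non-negative supermartingales used below are set to zero if a waiting period never ends.

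For (E1), let $M=\max_{B_{4s}}\pk\le CL$. The non-negative supermartingale $1-f_-$ starts at most at $M+1$. As $H$ is large, it is at least $M+2$ when the round ends. So, given the past, each round ends without visiting $x$ with probability at most $1-c/L$. Thus $\P(F_x)\le m^N(1-c/L)^{m-N}\le e^{-cL^4}$.

For (E2), let $M'=1+\max_{B_{2Hs}}\pk\le CL$. The non-negative supermartingale $M'-f_+$ is at most $M'-1$ at the neighbors of $x$ and at least $M'-\frac12$ at $x$. So each visit to $x$ is followed by another with conditional probability at most $1-c/L$, and $\P(F_x)\le(1-c/L)^N$.
\end{proof}

\begin{lem}\label{lem-tail}
Let $\phi$ be tame on $B_s$ and let $\chi$ be a $\{0\}$-profile vanishing off $B_s$. Under the field $\chi\phi$, in both experiments,
\[
\P\Big(\bigcup_{x\in B_s}F_x\Big)\le e^{-L^3}.
\]
\end{lem}

\begin{proof}
Fix $x$, $\phi$ and the experiment. Let $p_j$ be the supremum of $\P(F_x)$ over admissible lists of length $j$, over channels operating $Q_1,\dots,Q_j$, and over $Z_j$-profiles $\chi$ vanishing off $B_s$, the field being $\chi\phi$ outside the boxes $Q_i$. We show that
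\begin{equation}\label{eq-pj}
p_j\le2e^{-cL^4}+e^{-1}p_{j+1},\qquad 0\le j<J.
\end{equation}
Since $p_J\le1$, this gives $p_0\le2e^{-2L^3}$, and the lemma follows by a union bound.

Fix data as in the definition of $p_j$. Set $t_0=t_x=\Lambda$ and $t_{y_i}=\max\{\Lambda,2\rho_i\}$. Then
\[
\chi':=\min\Big\{\chi,\ \max_{v\in Z_j}\eta(|\cdot-v|/t_v)\Big\}
\]
is a $Z_j$-profile. Outside $\bigcup_iB(y_i,4\rho_i)$ it is non-zero at no more than $CJ\Lambda^2$ vertices. The field at these vertices multiplies the probability of any path by at most $(1+\ep)^{CJ\Lambda^2}\le2$. By Lemma \ref{lem-wild}, $\P(F_x)\le2e^{-cL^4}$ under $\chi'\phi$.

Next apply \eqref{eq-russo2} between $\chi'\phi$ and $\chi\phi$. A vertex $y$ contributes only if $y\in B_s$ and $|y-v|>t_v$ for all $v\in Z_j$. Appending it therefore gives an admissible list of length $j+1$, with $\rho_{j+1}=\dist(y,Z_j)/\Lambda\le s/\Lambda$. The event $F_x$ is $Q_{j+1}$-blind, and the interpolated profiles are $Z_{j+1}$-profiles. By Lemma \ref{lem-norm}(c) and \eqref{eq-one}, the term of $y$ is at most $2L^{17}\ep\Lambda^2\dist(y,Z_j)^{-2}p_{j+1}$. The sum over $y$ is at most
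\[
CL^{17}\ep\Lambda^2JL\,p_{j+1}\le CL^{-5}p_{j+1},
\]
which proves \eqref{eq-pj}.
\end{proof}

We can now estimate the damping produced by an annulus that carries no interaction.

\begin{lem}\label{lem-free}
Let $1\le s\le r\le R$, let $\chi\phi$ be as in Lemma \ref{lem-tail}, and let $g$ be an insertion in $B_s$. Then
\[
\|\Delta_r[\chi\phi,g]\|\le CL^{16}(s/r)^\kappa\,\|\Delta_s[\chi\phi,g]\|+2e^{-L^3}\|g\|_\infty
\]
holds with $\kappa=1$. If $\chi\phi$ and $g$ are even, it holds with $\kappa=2$.
\end{lem}

\begin{proof}
We drop $[\chi\phi,g]$ from the notation and put $\sigma=s/r$. By Lemma \ref{lem-norm}(b) we may assume that $L^8\sigma$ is below a small constant.

We begin with two kernels of \srw. For an edge $u'$ leaving $B_r$, let $f(z)$ be the probability of leaving through $u'$ when started at $z$, and put $\nu(u')=f(0)$. For $|z|\le2Hs$ the difference estimates give
\begin{equation}\label{eq-diff}
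|f(z)-f(0)|\le C\sigma f(0),\qquad|f(z)+f(-z)-2f(0)|\le C\sigma^2f(0).
\end{equation}
Let $\beta$ be a possible endpoint of a round, and start the walk there. Let $p(\beta,\alpha)$ be the probability that it first hits $B_{3s}$ at $\alpha$, before leaving $B_r$. Let $p_{\rm out}(\beta,u')$ be the probability that it leaves through $u'$ before hitting $B_{3s}$, and $p(\beta)=\sum_{u'}p_{\rm out}(\beta,u')$. Optional stopping of $\pk$ gives $p(\beta)\ge c/L$. Also,
\[
p_{\rm out}(\beta,u')-p(\beta)f(0)=f(\beta)-f(0)-\sum_\alpha p(\beta,\alpha)\big(f(\alpha)-f(0)\big).
\]
As $p(-\beta,-\alpha)=p(\beta,\alpha)$, we get from \eqref{eq-diff} that
\begin{gather}
p_{\rm out}(\beta,u')=p(\beta)\nu(u')\big(1+\theta(\beta,u')\big),\notag\\
|\theta(\beta,u')|\le CL\sigma,\qquad|\theta(\beta,u')+\theta(-\beta,u')|\le CL\sigma^2.\label{eq-theta}
\end{gather}

Let $p_{\rm in}(u,\alpha)$ be the probability that a passage entering through $u$ first hits $B_{3s}$ at $\alpha$, and let $p'(u)$ be its sum over $\alpha$. Reversing paths, and writing $\check u$ for the reversal of $u$,
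\[
p_{\rm in}(u,\alpha)=4\sum_\beta\pi(\alpha,\beta)\,p_{\rm out}(\beta,\check u),
\]
where $\pi(\alpha,\beta)=\pi(-\alpha,-\beta)$ is the probability that \srw\ from $\alpha$ leaves $B_{Hs}$ at $\beta$ before returning to $B_{3s}$. Let $\mu$ be the even probability measure proportional to $\sum_\beta\pi(\alpha,\beta)p(\beta)$. Averaging \eqref{eq-theta} over $\beta$ gives
\[
p_{\rm in}(u,\alpha)=p'(u)\mu(\alpha)\big(1+\theta'(\alpha,u)\big),
\]
where $\theta'$ also satisfies \eqref{eq-theta}. (Normalizing by $p'(u)$ costs a factor $1+O(L\sigma^2)$, because $\mu$ is even.)

Call the part of a passage after it first hits $B_{3s}$, if it does, a \emph{dive}. A dive consists of one or more rounds, separated by \srw\ paths back to $B_{3s}$, and of a final path out of $B_r$. Let $\alpha_i$ be the starting point of the $i$-th dive and $\beta_i$ the endpoint of its last round.

Define $\widetilde\Delta_r$ as $\Delta_r$, except that at the end of the $m$-th dive $g$ is frozen and the field is set to zero. This changes nothing if by then every vertex of $B_s$ has been visited $N$ times. Under any tester, the first $m$ rounds are part of an experiment (E1). Hence Lemmas \ref{lem-norm}(a) and \ref{lem-tail} give
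\[
\|\Delta_r-\widetilde\Delta_r\|\le2e^{-L^3}\|g\|_\infty.
\]

To bound $\widetilde\Delta_r$, run $k\le m$ dives from independent starting points of law $\mu$. Let $\Gamma_k(\boldsymbol\alpha,\boldsymbol\beta)$ be the expectation of $g$ on the event that $(\alpha_i,\beta_i)_{i\le k}$ take the given values. The signed measure $\Gamma_k$ has total mass zero, since $g$ is a martingale. Its total variation is at most $\|\Delta_s\|$ by Lemma \ref{lem-norm}(c). In the even case it is invariant under $(\boldsymbol\alpha,\boldsymbol\beta)\mapsto(-\boldsymbol\alpha,-\boldsymbol\beta)$.

Fix a history $h$ and the set $I$ of its passages that contain a dive. Let $k=\min\{|I|,m\}$, and let $(u_i,u_i')_{i\le k}$ be the edges of the first $k$ passages in $I$. By the two factorizations above, the contribution of $I$ to $\widetilde\Delta_r(h)$ is $K(h,I)$ times
\begin{equation}\label{eq-expand}
\sum_{\boldsymbol\alpha,\boldsymbol\beta}\Gamma_k(\boldsymbol\alpha,\boldsymbol\beta)\prod_{i=1}^k\big(1+\theta'(\alpha_i,u_i)\big)\big(1+\theta(\beta_i,u_i')\big).
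\end{equation}
Here $K(h,I)$ is the probability of the given exits and of $I$ for the device that runs \srw\ in each passage, but draws the exits of the first $m$ dives independently from $\nu$. In particular $\sum_IK(\cdot,I)$ is a channel.

Expand the product in \eqref{eq-expand}. The constant term contributes zero. The terms of degree at least two contribute at most $C(mL\sigma)^2\|\Delta_s\|$. The linear terms contribute at most $CmL\sigma\|\Delta_s\|$. In the even case only their even parts matter, so they contribute at most $CmL\sigma^2\|\Delta_s\|$. Hence $\|\widetilde\Delta_r\|\le CL^{16}\sigma^\kappa\|\Delta_s\|$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{thm-infl}.}
In {\bf Step I} we show that the damping of Lemma \ref{lem-free} survives when the annulus carries an interaction. This gives \eqref{eq-infl} for even fields. In {\bf Step II} we compare a regular field with its even part.

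\smallskip
\noindent{\bf Step I.}
Let $1\le s\le r\le R$, let $\phi$ be tame on $B_r$, let $\chi$ be a $\{0\}$-profile, and let $g$ be an insertion in $B_s$. Set
\[
[g]_s:=\|\Delta_s[\chi\phi,g]\|+s^{-8L}\|g\|_\infty .
\]
The second term serves to absorb the additive error in Lemma \ref{lem-free}. We claim that with $A=C_1L^{16}$, for a large absolute constant $C_1$,
\begin{equation}\label{eq-prop}
\|\Delta_r[\chi\phi,g]\|\le A\,(s/r)^\kappa\,[g]_s,
\end{equation}
where $\kappa=1$ in general, and $\kappa=2$ if $\phi$, $\chi$ and $g$ are even.

We argue by induction on $\lceil\log_2(r/s)\rceil$. For $r\le32s$ the claim follows from Lemma \ref{lem-norm}(b). Otherwise let
\[
\zeta(z):=\max\{\eta(|z|/2s),\,1-\eta(4|z|/r)\},\qquad\chi_t:=(1-t)\min\{\chi,\zeta\}+t\chi .
\]
The $\chi_t$ are $\{0\}$-profiles that agree with $\chi$ except where $2s<|z|<r/2$. On $B_{r/4}$, the profile $\chi_0$ agrees with $\min\{\chi,\eta(|\cdot|/2s)\}$, which vanishes off $B_{4s}$. Apply Lemma \ref{lem-free} with the radii $4s$ and $r/4$, and Lemma \ref{lem-norm}(b) on both sides. As $2e^{-L^3}\le(s/r)^2s^{-8L}$, this gives
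\begin{equation}\label{eq-half}
\|\Delta_r[\chi_0\phi,g]\|\le\tfrac12A\,(s/r)^\kappa\,[g]_s,
\end{equation}
and fixes our choice of $C_1$.

It remains to bound the terms of \eqref{eq-russo1} for $\phi^t=\chi_t\phi$. Let $d=|y|\in(2s,r/2)$. The boxes $B_{d/2}$ and $B(y,d/20)$ are disjoint and lie in $B_{2d}$. We use Lemma \ref{lem-norm}(b), with \eqref{eq-prop} for the radii $s$ and $d/2$ in the first box and \eqref{eq-one} in the second, to get
\[
\|\Delta_{2d}[\chi_t\phi,g\,g_y]\|\le CAL^{17}\ep\,(s/d)^\kappa d^{-2}\,[g]_s.
\]
Moreover $(2d)^{-8L}\le4^{-8L}s^{-8L}\le\ep d^{-4}s^{-8L}$. So $[g\,g_y]_{2d}$, computed in the field $\chi_t\phi$, satisfies the same bound. In the even case we replace each $g_y$ by $(g_y+g_{-y})/2$. This changes neither the sum over $y$ nor the bound, and it makes the insertion even. Now \eqref{eq-prop} for the radii $2d$ and $r$ yields
\[
\|\Delta_r[\chi_t\phi,g\,g_y]\|\le CA^2L^{17}\ep\,(s/r)^\kappa d^{-2}\,[g]_s .
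\]
Both uses of \eqref{eq-prop} involve a ratio of radii at most $r/(4s)$, so the induction hypothesis applies. Summing over $y$ gives at most $CA^2L^{18}\ep\,(s/r)^\kappa[g]_s$. Since $CAL^{18}\ep\le\frac12$, this together with \eqref{eq-half} proves \eqref{eq-prop}.

\smallskip
\noindent{\bf Step II.}
By translation, take $D=B_R$, and let $\phi$ be $R$-regular on it. In particular $\phi$ is tame. Write $\psi=\psi_++\psi_-$ with $\psi_\pm=(\psi\pm\bar\psi)/2$, and note that $[g_{0,\psi_\pm}]_1\le4\|\psi_\pm\|$. From \eqref{eq-prop} with $\chi\equiv1$ and $\kappa=1$,
\begin{equation}\label{eq-odd}
\|\partial_{0,\psi_-}K^\phi_{B_R}\|\le2A\|\psi-\bar\psi\|/R .
\end{equation}

Turning to $\psi_+$, let
\[
\xi_y:=\tfrac12\,\eta(4|y|/R)\,(\bar\phi_{-y}-\phi_y),\qquad\phi^t:=\phi+t\xi,\quad 0\le t\le1.
\]
Each $\phi^t_y$ is a convex combination of $\phi_y$ and $\bar\phi_{-y}$. The field $\phi^t$ is $(R/5)$-regular on $B_R$, hence tame, and $\phi^1$ is even on $B_{R/4}$. So \eqref{eq-prop} with $\kappa=2$ and $r=R/4$, followed by Lemma \ref{lem-norm}(b), gives
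\begin{equation}\label{eq-even}
\|\partial_{0,\psi_+}K^{\phi^1}_{B_R}\|\le64A\|\psi\|/R^2.
\end{equation}
This derivative does not depend on the value of the field at the origin. We may thus compare $\phi^1$ with $\phi$ by \eqref{eq-russo1}, taking $g=g_{0,\psi_+}$ and summing over $1\le|y|<R/2$. For $d=|y|$, the regularity of $\phi$ gives $\|\xi_y\|\le3d\ep/R$ and $\|\xi_y-\bar\xi_y\|\le\ep/R$. Apply \eqref{eq-infl} in the disjoint boxes $B_{d/20}$ and $B(y,d/20)$. By Lemma \ref{lem-norm}(b),
\[
[g\,g_y]_{2d}\le\frac{CL^{17}\|\psi\|}{d^2}\cdot\frac{CL^{17}\ep}{Rd}+4(2d)^{-8L}\|\psi\|\|\xi_y\|\le\frac{CL^{34}\ep\|\psi\|}{Rd^3}.
\]
Then \eqref{eq-prop} with $\kappa=1$ bounds the term of $y$ by $CAL^{34}\ep\|\psi\|R^{-2}d^{-2}$. The sum over $y$ is at most $CAL^{35}\ep\|\psi\|R^{-2}\le A\|\psi\|R^{-2}$. Adding this to \eqref{eq-odd} and \eqref{eq-even}, and using $65A\le L^{17}$, we obtain \eqref{eq-infl} for $r=R$. \qed

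\section{Proofs of Theorems \ref{thm-couple} and \ref{thm-rec}}\label{sec-appl}

With Theorem \ref{thm-infl} proved, Lemma \ref{lem-tail} holds for all $1\le s\le e^L$. Channels do not record time, so to prove Theorem \ref{thm-couple} we read both position and time from the visits to a few marked vertices.

\begin{lem}\label{lem-compare}
Let $\psi=\bar\psi$ be a perturbation with $\|\psi\|\le\ep$, let $1\le\ell\le R\le e^L$, and let $Z\ni0$ be finite. Suppose that $\chi_0,\chi_1:\Z^2\to[0,1]$ vanish off $B_{2R}$ and change by at most $1/\ell$ between neighbors. Let $E$ be an event that is $B(y,\rho)$-blind whenever $\chi_0(y)\ne\chi_1(y)$, $\rho\le\ell$ and $B(y,\rho)\cap Z=\varnothing$. Then the laws $\P^i$ of the walks from the origin in the fields $\chi_i\psi$ satisfy
\[
|\P^1(E)-\P^0(E)|\le CL^{17}\|\psi\|\big(L\,\#Z+R^2/\ell^2\big).
\]
\end{lem}

\begin{proof}
In \eqref{eq-russo2}, each $y\in Z$ contributes at most $2\|\psi\|$. For $y\notin Z$ let $\rho_y=\min\{\ell,\dist(y,Z)/2\}$. The interpolated fields are $\rho_y$-regular on $B(y,\rho_y)$. By Lemma \ref{lem-norm}(c) and Theorem \ref{thm-infl}, such a $y$ contributes at most $L^{17}\|\psi\|\rho_y^{-2}$. Now sum over $y\in B_{2R}$.
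\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{thm-couple}.}
Let $L=\lfloor\delta^{-1/100}\rfloor$. If $n\le L^{40}$, coupling step by step makes the walks coincide except with probability $\delta n^2\le L^{-20}$. So assume that $L^{40}<n\le e^{L+1}$, and set
\[
R:=L\sqrt n\le e^L/2,\qquad\ell:=\sqrt n/L^2,\qquad p:=L^{26}/n.
\]
Let $\psi=\bar\psi$ be the perturbation whose rule is $q$ during the first $N$ visits. The number $1+\psi(w)$ is a product of at most $N$ factors, the $k$-th of which is within $\delta k$ of $1$. Hence $\|\psi\|\le2\delta N^2\le2L^{-90}$.

Let $Y$ be the walk in the field $\chi_1\psi$, where $\chi_1=\eta(|\cdot|/R)$. Let $Z'$ be the part of the grid $\lfloor\ell/L^2\rfloor\Z^2$ lying in $B_{2R}$, so that $\#Z'\le CL^{10}$. Let $Z''$ contain each vertex of $B_R$ independently with probability $p$, so that $\E\,\#Z''\le CL^{28}$.

For a walk independent of $Z''$, let $\tau$ be its exit time from $B_R$. Let $V(t)$ be its number of visits to $Z''$ by time $t$, and $U(t)$ the number of distinct vertices of $Z''$ visited by then. We claim that each of $Y$ and $S$ has the following properties, except with probability $CL^{-2}$.
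\begin{itemize}
\item[(i)] No vertex is visited more than $N$ times before $\tau$.
\item[(ii)] Every piece of the path before $\tau$ of diameter at least $40\ell$ meets $Z'$.
\item[(iii)] We have $|V(t)-pt|\le pn/L^6$ for all $t\le2n$ with $t<\tau$. If $\tau>n$, then $U(n)/p$ is within $n/L^6$ of the size of the range at time $n$.
\end{itemize}
We prove this for $Y$; taking $\psi=0$ gives it for $S$. Property (i) follows from Lemma \ref{lem-tail} for (E2), with $s=2R$. Given a path that satisfies (i), and $t\le2n$ with $t<\tau$, the variances of $V(t)$ and $U(t)$ are at most $3pNn$. By Chebyshev's inequality, each deviates from its mean by $pn/(2L^6)$ with probability at most $CL^{-9}$. Applying this at $CL^7$ times, spaced at most $n/L^7$ apart, and using the monotonicity of $V$, we get (iii).

For (ii), take an $\ell$-net of $B_R$ with at most $CL^6$ points. For $z$ in this net, let $E_z$ be the event that the walk goes from $B(z,\ell)$ to the complement of $B(z,16\ell)$ without meeting $Z'$, having made at most $N\#Z'$ visits to $Z'$ before. If (i) holds and (ii) fails, then some $E_z$ occurs. Let $\chi_0=\min\{\chi_1,\zeta\}$, where $\zeta$ vanishes on the ring $8\ell\le|\cdot-z|\le10\ell$ and grows linearly in $|\cdot-z|$ to $1$ over a distance $\ell$ on either side. Lemma \ref{lem-compare} applies to $E_z$ with $Z=Z'$, and gives $|\P^1(E_z)-\P^0(E_z)|\le CL^{-62}$.

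Under $\P^0$ consider successive trials, each of which starts when $|Y-z|=\lceil9\ell\rceil$ and ends when the walk hits $Z'$ or leaves the ring. By optional stopping of $\pk$, \srw\ hits the grid before moving ten grid spacings with probability at least $c/L$. The ring is at least $2L^2$ spacings wide. So each trial ends by leaving the ring with conditional probability at most $e^{-cL}$. On $E_z$ one of the first $N\#Z'+1$ trials ends in this way. Hence $\P^0(E_z)\le CL^{15}e^{-cL}$, and a union bound over $z$ gives (ii).

By standard estimates, $S$ also has the following property, except with probability $CL^{-2}$.
\begin{itemize}
\item[(iv)] Up to time $2n$ it stays in $B_{R/2}$, and it moves by at most $\ell$ in any time interval of length $2n/L^6$. It does not visit the origin at any time within $2n/L^6$ of $n$.
\end{itemize}

Let $Z=Z'\cup Z''$. The \emph{itinerary} of a walk is the list of its successive positions in $Z$, with repetitions, before it leaves $B_{2HR}$. Given $Z''$, apply Lemma \ref{lem-compare} with $\chi_0=0$ and with $R$ in place of $\ell$. On average over $Z''$, the itineraries of $Y$ and $S$ are at total variation distance at most $CL^{17-90+29}$. We couple the walks optimally given $Z''$; each of them separately remains independent of $Z''$. We also couple $X$ with $Y$ so that they agree up to $\tau^Y$ when $Y$ satisfies (i). Except with probability $CL^{-2}$, the itineraries agree and (i)--(iv) hold. We work on this event.

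Let $k\le n$ with $k<\tau^Y$. Let $j\le k$ be the last time at which $Y$ is in $Z$, and $j'$ the time of the corresponding visit of $S$. Then $S_{j'}=Y_j$ and $V^S(j')=V^Y(k)$. By (iii) the latter is less than $V^S(2n)$, so $j'<2n$, and then (iii) gives $|j'-k|\le2n/L^6$. By (ii) and (iv),
\[
|Y_k-S_k|\le|Y_k-Y_j|+|S_{j'}-S_k|\le42\,\ell .
\]
In particular $|Y_k|\le R-1$, so $k+1<\tau^Y$. It follows that $\tau^Y>n$, that $X$ and $Y$ agree up to time $n$, and that $\max_{k\le n}|X_k-S_k|\le42\sqrt n/L^2$.

Finally take $k=n$. The visits of $Y$ to the origin by time $n$ match those of $S$ by time $j'$, and by (iv) also those of $S$ by time $n$. Likewise $U^Y(n)=U^S(j')$, while
\[
|U^S(j')-U^S(n)|\le|V^S(j')-V^S(n)|=|V^Y(n)-V^S(n)|\le2pn/L^6.
\]
By (iii), the sizes of the two ranges differ by at most $4n/L^6$. For small $\delta$ these bounds imply the stated ones. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{thm-rec}.}
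Here the constants may depend on $(\delta_e)$. The conductances are bounded above and below, so the walk $X$ is uniformly elliptic. Hence it leaves every box, and it suffices to show that it visits the origin infinitely often.

At each $x$ the walk follows a rule $q_x$. This rule is a smooth function of the four numbers $\delta_e$ with $e\ni x$, and it is uniform once all four edges have been crossed. Reflecting it exchanges the values of $\delta_e$ on opposite edges. Let $\phi_x^k$ be the perturbation whose rule is $q_x$ during the first $k^2$ visits and uniform afterwards, so that $1+\phi^k_x$ is a product of at most $k^2$ factors $4q_x$. For large $|x|$ set
\[
\phi_x:=\sum_k\theta_k(x)\,\phi_x^k,\qquad\theta_k(x):=\big(1-\big|\log|x|-k\big|\big)_+ .
\]
The weights $\theta_k$ sum to one and have first differences $O(1/|x|)$. So \eqref{eq-decay} gives, for neighbors $x,x'$,
\begin{equation}\label{eq-phi}
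\|\phi_x\|\le\frac{C}{(\log|x|)^{58}},\qquad
\|\phi_x-\bar\phi_x\|+\|\phi_x-\phi_{x'}\|\le\frac{C}{|x|(\log|x|)^{58}}.
\end{equation}

Fix a large $\rho$. Let $\P^1$ be the law of the walk that follows $q_x$ in $B_\rho$ and the rule of $\phi_x$ outside. To realize it, draw independent labels $k(x)$ with laws $\theta_\cdot(x)$, and let each $x\notin B_\rho$ turn uniform after $k(x)^2$ visits. This walk agrees with $X$ unless some $x\notin B_\rho$ still has an uncrossed edge after $k(x)^2$ departures. By ellipticity, the total variation distance between $\P^1$ and the law of $X$ is at most
\[
\sum_{|x|>\rho}C\exp\big(-c(\log|x|)^2\big)\le C/\rho.
\]

Fix $M\ge1$ and $R>32\rho$. Let $E$ be the event that the walk leaves $B_R$ having visited the origin at most $M$ times. Let $\P^0$ be defined as $\P^1$, with $\phi_x$ multiplied by
\[
\chi(x):=\max\{\eta(|x|/2\rho),\,1-\eta(4|x|/R)\}.
\]
In \eqref{eq-russo2} only vertices with $2\rho<|y|<R/2$ contribute. For such a $y$ take $L=\lceil\log|y|\rceil$ and $D=B(y,|y|/20)$. This box misses $B_\rho$, and $E$ is $D$-blind. The perturbations in $D$ depend on at most $(L+2)^2\le N$ letters. By \eqref{eq-phi}, the interpolated perturbations form a $(|y|/20)$-regular field on $D$, provided $\rho$ is large. By Lemma \ref{lem-norm}(c) and Theorem \ref{thm-infl},
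\[
|\P^1(E)-\P^0(E)|\le\sum_{|y|>2\rho}\frac{C(\log|y|)^{17-58}}{|y|^2}\le\frac{C}{(\log\rho)^{40}},
\]
uniformly in $M$ and $R$.

Until it leaves $B_{R/4}$, the walk under $\P^0$ coincides with a uniformly elliptic walk that does not depend on $R$ and makes \srw\ steps outside $B_{4\rho}$. The latter is in $B_{4\rho}$ infinitely often, hence at the origin infinitely often. Therefore $\P^0(E)\to0$ as $R\to\infty$, and
\[
\P(X\text{ visits the origin at most }M\text{ times})\le\frac{C}{\rho}+\frac{C}{(\log\rho)^{40}} .
\]
Letting $\rho\to\infty$ shows that this probability is zero for every $M$. \qed

\end{document}
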